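\documentclass[twoside,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Vac}{\mathbb{V}^{\kappa}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gev}{\mathfrak{g}_{\bar 0}}
\newcommand{\gm}{\mathfrak{g}_{<0}}
\newcommand{\ghat}{\widehat{\mathfrak{g}}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\nilp}{\mathfrak{n}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ep}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\KLb}{\overline{\mathrm{KL}}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
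\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Quantized Lie superalgebras at roots of unity]{The Kazhdan-Lusztig correspondence for Lie superalgebras of classical type at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Kazhdan-Lusztig correspondence for Lie superalgebras of type A-G at roots of unity. The shifted level $\kappa$ is a rational number of either sign whose numerator avoids an explicit finite set. The first main result describes the braided tensor category of finite dimensional modules over the Drinfeld-Jimbo type superalgebra with divided powers at $e^{\pi i/\kappa}$. It is the quotient of the Kazhdan-Lusztig category of the affine Lie superalgebra by the modules whose associated variety is not the whole space. We also prove that 1) the two categories are equivalent exactly when the vacuum module is simple and 2) at every non-critical level, Whittaker coinvariants give an exact tensor functor on the Kazhdan-Lusztig category.
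\end{abstract}

\maketitle

\section{Introduction}
We first recall the objects to be compared. Let $\g$ be a Lie superalgebra of type A-G in Kac's classification \cite{K}. By this we mean one of $\mathfrak{sl}(m|n)$ with $m\neq n$, $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(m|2n)$, $F(4)$, $G(3)$, or $D(2,1,\alpha)$ with $\alpha$ rational. Fix a Cartan subalgebra $\h$, any simple root system, and a non-degenerate even supersymmetric invariant form $(\,,)$ which takes rational values on roots.

Geer \cite{G} proved that over formal power series the braided tensor category defined by the Knizhnik-Zamolodchikov (KZ) equations of $\g$ is equivalent to the category of modules over the Drinfeld-Jimbo type superalgebra. For simple Lie algebras this is a theorem of Drinfeld. Kazhdan and Lusztig \cite{KL} extended Drinfeld's theorem to roots of unity, replacing $\g$-modules by modules over the affine Lie algebra at a negative level. For superalgebras such a correspondence has appeared for $\mathfrak{gl}(1|1)$ and a few related solvable examples \cite{CMY1,CLR}, and for $\mathfrak{osp}(1|2n)$ at irrational levels \cite{CMY2}. The case of superalgebras of type I is proposed in \cite{CMSY}.

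At roots of unity even the statement has to change. The form is usually positive on the roots of one simple factor of $\gev$ and negative on those of another, and then no level is negative. At positive levels the affine category fails to be rigid already for $\mathfrak{sl}(2)$. This was shown by McRae and Yang \cite{MY}, who constructed in that case an exact, non-faithful tensor functor to the quantum group. We will construct such a functor for $\g$ and show that it is a quotient functor.

For $\kappa\in\C^{\times}$ let $\KL_{\kappa}$ be the Kazhdan-Lusztig category of finitely generated modules over the affine Lie superalgebra of $\g$ at shifted level $\kappa$ (see \S\ref{SS:affine}). It is braided monoidal, and its unit is the vacuum module $\Vac$. Adding all submodules of its objects gives an abelian category $\KLb_{\kappa}$. Put $\gm=t^{-1}\g[t^{-1}]$. We call a module \emph{small} if none of its vectors generates a free $U(\gm)$-module of rank one. For an object of $\KL_{\kappa}$ this means that its associated variety is not all of $\gev^{*}$ (Remark \ref{R:variety}).

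Let $\Phi$ be the set of roots $\alpha$ such that $\alpha/2$ is not a root. Our assumption on the level is
\begin{equation}\label{E:level}
\kappa\in\Q^{\times},\qquad (\alpha,\beta)/\kappa\notin\Z\setminus\{0\}\quad\text{for all }\alpha,\beta\in\Phi .
\end{equation}
This excludes finitely many numerators of $\kappa$. For $\mathfrak{gl}(m|n)$ with the supertrace form it allows every numerator other than $\pm1,\pm2$. Set $\zeta=e^{\pi i/\kappa}$. Let $\Rep U_{\zeta}$ be the category of finite dimensional weight modules over the Drinfeld-Jimbo type superalgebra with divided powers at $\zeta$ (see \S\ref{S:DJ}).

\begin{theorem}\label{T:main} (proof in \S\ref{SS:proofmain})
Assume \eqref{E:level}. There is an exact functor $\Wh:\KLb_{\kappa}\to\Rep U_{\zeta}$ which kills exactly the small modules and induces an equivalence
$$\KLb_{\kappa}/(\text{small modules})\;\xrightarrow{\ \sim\ }\;\Rep U_{\zeta}.$$
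Its restriction to $\KL_{\kappa}$ is an essentially surjective braided tensor functor. It takes the module induced from a finite dimensional weight $\g$-module $V$ to a module with the same character as $V$.
\end{theorem}

In particular, the simple $U_{\zeta}$-modules correspond bijectively to the simple affine modules that are not small, and corresponding composition multiplicities are equal. The two remaining main results are stated below.

\subsection{The case of an equivalence}

\begin{theorem}\label{T:equiv} (proof in \S\ref{SS:proofequiv})
Assume \eqref{E:level}. The braided tensor functor $\Wh:\KL_{\kappa}\to\Rep U_{\zeta}$ is an equivalence if and only if $\Vac$ is simple.
\end{theorem}

Let $\g$ be $\mathfrak{sl}(n|1)$, $\mathfrak{osp}(2|2n)$ or $\mathfrak{osp}(1|2n)$, with the form positive on even roots. Gorelik and Kac \cite{GK} showed that $\Vac$ is simple for $\kappa\notin\Q_{\geq0}$. So for these superalgebras the Kazhdan-Lusztig equivalence holds in its original form at all negative levels satisfying \eqref{E:level}. For general results on the rigidity of such categories see \cite{M}.

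\subsection{A fiber functor}
Choose $p\in\h$ whose values on the simple roots lie in $i\mathbb{R}_{>0}$ and are linearly independent over $\Q$. Let $\chi$ be the character of $\gm$ with $\chi(xt^{-1})=\kappa(p,x)$ and $\chi(xt^{-n})=0$ for $n\geq2$. Our functor is
$$\Wh(M)=M\big/\operatorname{span}\{ym-\chi(y)m : y\in\gm,\ m\in M\}.$$
Let $\rk M$ be the largest rank of a free $U(\gm)$-submodule of $M$.

\begin{theorem}\label{T:fiber} (proof in \S\ref{S:Wh} and \S\ref{SS:tensor})
Let $\kappa$ be any non-zero complex number. Then $\Wh$ is exact on $\KLb_{\kappa}$, and $\dim\Wh(M)=\rk M$. On $\KL_{\kappa}$ it is a tensor functor to superspaces.
\end{theorem}

At the rational levels excluded by \eqref{E:level} Theorem \ref{T:fiber} still applies, but we do not identify the quotient category.

Here is an outline of the argument and of its debts. Exactness follows from a rank count, modeled on Skryabin's freeness argument \cite{Sk}. It uses an irregular module of the kind studied for Lie algebras in \cite{Fed,FR}. The tensor structure comes from the dynamical KZ equations of \cite{FMTV}, and the braiding becomes a Stokes matrix. That these equations quantize a semisimple Lie algebra over formal power series is due to Toledano Laredo \cite{TL}, see also \cite{TLX}. Representations of quantum $\mathfrak{gl}(n)$ and $\mathfrak{gl}(m|n)$ were obtained from numerical Stokes matrices in \cite{X,LWX}. Stokes matrices are entire functions of $1/\kappa$, and we use this to show that all divided powers act. As in \cite{KL}, we then deform the level. The last step is to show, using projective modules, that every lattice stable under the divided powers comes from the affine side.

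\section{Preliminaries}\label{S:prelim}

This section fixes notation and collects what we need about affine Lie superalgebras. All modules are $\Z_{2}$-graded, morphisms are even, and the sign rule is understood.

\subsection{Lie superalgebras of type A-G}\label{SS:g}
Let $\g=\nilp_{-}\oplus\h\oplus\nilp_{+}$, with simple roots $\alpha_{i}$ and Chevalley generators $e_{i},f_{i}$. Let $Q\supset Q_{+}$ be the root lattice and its positive cone, and let $|\mu|$ be the parity of $\mu\in Q$. Root spaces are one dimensional. An element of $\nilp_{+}$ that commutes with all $f_{i}$ is zero, and similarly for $\nilp_{-}$. For a non-isotropic root $\beta$ put $\langle\lambda,\beta^{\vee}\rangle=2(\lambda,\beta)/(\beta,\beta)$. Let $\Omega=\sum x^{a}\otimes x_{a}$ be the Casimir tensor, $\Omega_{0}$ its component in $\h\otimes\h$, and $C=\sum x^{a}x_{a}$.

Let $\Lambda\subset\h^{*}$ be the group of weights that are integral on the even coroots. Let $\Rep\g$ be the category of finite dimensional modules on which $\h$ is diagonalizable. These modules separate the elements of $U(\g)$. If $V_{0}$ is a simple finite dimensional $\gev$-module, then $U(\g)\otimes_{U(\gev)}V_{0}$ has character $\ch(\wedge\g_{\bar1})\ch V_{0}$, and so has a greatest weight. It follows that every element of $\Lambda$ is the difference of the greatest weights of two objects of $\Rep\g$.

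\subsection{Affine modules}\label{SS:affine}
We will vary the inverse $\hbar$ of the level. Put $\OO=\C[[\ep]]$ and $\KK=\C((\ep))$, where $\hbar=\kappa^{-1}+\ep$. The ground ring $\Bbbk$ will be $\C$ (with $\hbar\in\C^{\times}$), $\C(\hbar)$, $\OO$ or $\KK$. The affine Lie superalgebra $\ghat$ has generators $x_{n}=xt^{n}$ and relations
$$[x_{m},y_{n}]=[x,y]_{m+n}+m\delta_{m+n,0}\bigl(\hbar^{-1}(x,y)-\tfrac12\mathrm{Kil}(x,y)\bigr),$$
where $\mathrm{Kil}$ is the Killing form. In the definition of $\chi$ we replace $\kappa$ by $\hbar^{-1}$. We write $[m]$ for the class of $m$ in $\Wh(M)$. The Sugawara operators
\begin{equation}\label{E:Sug}
L_{-1}=\hbar\sum_{m\geq0}\sum_{a}x^{a}_{-1-m}x_{a,m},\qquad
L_{0}=\frac{\hbar}{2}C+\hbar\sum_{m\geq1}\sum_{a}x^{a}_{-m}x_{a,m}
\end{equation}
satisfy $[L_{j},x_{n}]=-nx_{n+j}$.

A \emph{seed} is a finite dimensional complex $\g[t]$-module $N$ on which $\h$ is diagonalizable, and which is killed by all elements of $U(t\g[t])$ of large enough degree in $t$. An object of $\Rep\g$ is a seed with $t\g[t]$ acting by zero. The induced $\ghat$-module $\Ind_{\Bbbk}N=U(\gm)\otimes N\otimes\Bbbk$ satisfies $\Wh(\Ind_{\Bbbk}N)=N\otimes\Bbbk$.

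Let $\mathcal{K}_{\Bbbk}$ be the category of modules that are sums of images of such induced modules. Each homogeneous vector of such a module generates a seed, so $\mathcal{K}_{\Bbbk}$ is closed under subquotients. For $\Bbbk=\C$ and $\hbar=\kappa^{-1}$, the category $\KL_{\kappa}$ consists of the quotients of the modules $\Ind N$, and $\KLb_{\kappa}$ of their subquotients.

\begin{lemma}\label{L:generic}
Let $\Bbbk$ be $\C(\hbar)$ or $\KK$, let $N$ be a seed, and let $V\in\Rep\g$ be its restriction to $\g$. Then $\Ind_{\Bbbk}N\cong\Ind_{\Bbbk}V$. Induction is an equivalence from the category of subquotients of $\g$-modules $V\otimes\Bbbk$, $V\in\Rep\g$, to the category of subquotients of modules $\Ind_{\Bbbk}N$.
\end{lemma}
\begin{proof}
Filter $N$ by submodules whose successive quotients are killed by $t\g[t]$. This shows that the eigenvalues of $L_{0}$ on $\Ind N$ have the form $\hbar c+d$ with $c\in\C$ and $d\in\Z_{\geq0}$. Since $\hbar\notin\C$, the number $d$ defines a grading. The part of degree zero is killed by $t\g[t]$ and maps isomorphically to $\Ind N/\gm\Ind N=V\otimes\Bbbk$. The same filtration shows that it generates $\Ind N$ freely over $U(\gm)$.

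On vectors killed by $t\g[t]$ we have $L_{0}=\hbar C/2$. So in any subquotient such vectors have degree zero. Thus every non-zero subquotient has a non-zero part of degree zero. Hence every submodule is generated by its part of degree zero, and the lemma follows.
\end{proof}

\subsection{The tensor product}\label{SS:HLZ}
For $M\in\KL_{\kappa}$ let $M_{r}$ be the generalized eigenspaces of $L_{0}$, and let $\overline{M}=\prod M_{r}$, with projections $\pr_{r}$. Let $z_{1},\dots,z_{n}\in\C$ be distinct, and let $f(t)$ be a rational function with no other finite poles. Then $xf$ acts on $M_{1}\otimes\dots\otimes M_{n}$ by the sum of its expansions in the variables $t_{j}=t-z_{j}$. It acts on $\overline{M}$ by its expansion at $\infty$. An \emph{intertwining map} is a map $M_{1}\otimes\dots\otimes M_{n}\to\overline{M}$ commuting with these actions. Since the vertex superalgebra $\Vac$ is generated by its currents, this agrees with the vertex algebraic notion (see \cite{Z} and \cite[Ch.~9]{FBZ}).

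The objects of $\KL_{\kappa}$ are the $C_{1}$-cofinite grading-restricted generalized $\Vac$-modules on which $\h$ is diagonalizable. So the following theorem of Huang applies. It rests on \cite{HLZ}; for superalgebras see \cite{M}. We write $z_{jk}=z_{j}-z_{k}$.

\begin{theorem}[\cite{Hu}]\label{T:HLZ}
The category $\KL_{\kappa}$ is braided monoidal, with the following structure.
\begin{enumerate}
\item The product $M_{1}\boxtimes M_{2}$ is spanned by the coefficients of a logarithmic intertwining operator $\Y(m_{1},z)m_{2}$. Its value at $z=1$ is the universal intertwining map at the points $(1,0)$.
\item The series $\Y(m_{1},z_{1})\Y(m_{2},z_{2})m_{3}$ and $\Y(\Y(m_{1},z_{12})m_{2},z_{2})m_{3}$ converge to intertwining maps at $(z_{1},z_{2},0)$ for $|z_{1}|>|z_{2}|>0$ and $|z_{2}|>|z_{12}|>0$, respectively. The associativity isomorphism identifies them for real $z_{1}>z_{2}>z_{12}>0$.
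\item The braiding takes $\Y(m_{1},z)m_{2}$ to $\pm e^{zL_{-1}}\Y(m_{2},e^{\pi i}z)m_{1}$, with the sign of the super permutation $\tau$.
\end{enumerate}
\end{theorem}

\section{The Drinfeld-Jimbo type superalgebra at a root of unity}\label{S:DJ}

Here we define $U_{\zeta}$ and state the known facts about root vectors on which we rely. We write $q^{x}=e^{\pi i\hbar x}$ and $\zeta^{x}=e^{\pi ix/\kappa}$.

Let $U$ be the Drinfeld-Jimbo type superalgebra \cite{KT,Y} over $\KK$ or $\C((\hbar))$. Its generators $E_{i},F_{i}$ have weights $\pm\alpha_{i}$. The elements $K_{\mu}$, $\mu\in Q$, act on weight $\lambda$ by $q^{(\mu,\lambda)}$. With $K_{i}=K_{\alpha_{i}}$, our normalization is
$$[E_{i},F_{j}]=\delta_{ij}(K_{i}-K_{i}^{-1}),$$
$$\Delta(E_{i})=E_{i}\otimes K_{i}+1\otimes E_{i},\qquad \Delta(F_{i})=F_{i}\otimes1+K_{i}^{-1}\otimes F_{i}.$$
The subalgebras $U^{+}$ and $U^{-}$ are the quotients of the free algebras on the $E_{i}$ and on the $F_{i}$ by the radicals of the Hopf pairing $\eta$ with $\eta(E_{i},F_{j})=\pm\delta_{ij}$. The $R$-matrix is $q^{\Omega_{0}}\Theta$. Here $\Theta=\sum_{\mu\in Q_{+}}\Theta_{\mu}$ is the canonical element of $\eta$, with $\Theta_{\mu}\in U^{+}_{\mu}\otimes U^{-}_{-\mu}$ and $\Theta_{\alpha_{i}}=(-1)^{|\alpha_{i}|}E_{i}\otimes F_{i}$. Quasitriangularity gives
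\begin{gather}
(\Delta\otimes1)\Theta_{\mu}=\sum_{\nu}\Theta^{13}_{\nu}K_{\nu}^{(2)}\Theta^{23}_{\mu-\nu},\qquad
(1\otimes\Delta)\Theta_{\mu}=\sum_{\nu}\Theta^{13}_{\nu}K_{-\nu}^{(2)}\Theta^{12}_{\mu-\nu},\label{E:hex}\\
[1\otimes E_{j},\Theta_{\mu}]=\Theta_{\mu-\alpha_{j}}(E_{j}\otimes K_{j})-(E_{j}\otimes K_{j}^{-1})\Theta_{\mu-\alpha_{j}}.\label{E:int}
\end{gather}

Now work over $\KK$ and assume \eqref{E:level}. Let $\A^{+}$ and $\A^{-}$ be the $\OO$-algebras generated by the $E_{i}$ and by the $F_{i}$. For $\beta\in\Phi$ put $q_{\beta}=(-1)^{|\beta|}q^{(\beta,\beta)}$. Let $\ell_{\beta}\geq2$ be the order of $q_{\beta}$ modulo $\ep$. The divided powers of a root vector are $E_{\beta}^{(n)}=E_{\beta}^{n}/(n)_{q_{\beta}}!$, where $(n)_{x}=1+x+\dots+x^{n-1}$. If $\beta$ is isotropic we only allow $n\leq1$.

\begin{prop}[\cite{Hec,AY}]\label{P:root}
A reduced expression of a longest element of the Weyl groupoid gives an order on the positive roots $\beta\in\Phi$ and root vectors $E_{\beta}\in\A^{+}$, $F_{\beta}\in\A^{-}$ with the following properties.
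\begin{enumerate}
\item[(a)] We have $[E_{\beta},F_{\beta}]=K_{\beta}-K_{\beta}^{-1}$. The element $\Theta$ is the ordered product of factors $\Theta^{\beta}=\sum_{n}c_{\beta,n}E_{\beta}^{n}\otimes F_{\beta}^{(n)}$ with $c_{\beta,n}\in\OO^{\times}$. The ordered monomials $E^{a}$ and $F^{(a)}$ form bases of $U^{+}$ and $U^{-}$ which are dual up to units.
\item[(b)] Each $\beta$ lies in a simple system $\Pi$ with the following property. The function $\xi:Q\to\Z$ that is linear, $0$ on $\beta$ and $1$ on the rest of $\Pi$ has one sign on the roots before $\beta$ and the other sign on the roots after $\beta$. In $\Delta(E_{\beta})-E_{\beta}\otimes K_{\beta}-1\otimes E_{\beta}$ the weights of the first tensor factors have non-zero values of $\xi$, all of one sign. The same holds for $F_{\beta}$.
\item[(c)] The elements $E_{\beta},F_{\beta}$ belong to a family $E'_{\gamma},F'_{\gamma}$, $\gamma\in\Pi$, satisfying the relations of $U$ for $\Pi$. Together with the $K_{\mu}$ and the parity operator, this family generates the same $\OO$-algebra as the $E_{i},F_{i}$.
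\end{enumerate}
\end{prop}

Over a field these are the theorems on Lusztig isomorphisms and PBW bases for the bicharacter $(-1)^{|\mu||\nu|}q^{(\mu,\nu)}$, whose root system is $\Phi$. One passes to superalgebras by adjoining the parity operator; compare \cite{KT,Y}. Only the integrality needs a comment. The denominators in the Lusztig isomorphisms and their inverses are
$$(m)_{q_{\alpha}}!\prod_{s=0}^{m-1}\bigl(q_{\alpha}^{s}q^{2(\alpha,\gamma)}-1\bigr),$$
where $\alpha\neq\gamma$ belong to one simple system and $m$ is maximal with $\gamma+m\alpha\in\Phi$. Suppose $m>0$, so that $(\alpha,\gamma)\neq0$. If $\alpha$ is isotropic then $m=1$, and \eqref{E:level} says that this is a unit. Otherwise $m\leq3$ and $q^{2(\alpha,\gamma)}=q_{\alpha}^{-m}$. By \eqref{E:level}, $\ell_{\alpha}$ divides neither $2$ nor $m$. Hence $\ell_{\alpha}>m$, and again we have a unit.

Let $\dot U=\bigoplus_{\lambda\in\Lambda}U^{-}U^{+}1_{\lambda}$ be the version of $U$ with idempotents. Let $\dot U_{\OO}$ be its $\OO$-subalgebra generated by all $E_{\beta}^{(n)}1_{\lambda}$ and $F_{\beta}^{(n)}1_{\lambda}$. We define
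$$U_{\zeta}=\dot U_{\OO}/\ep\dot U_{\OO},$$
and $\Rep U_{\zeta}$ is the category of its finite dimensional $\Lambda$-graded modules. This is the analogue of Lusztig's form \cite{Lu}. Such forms and their Frobenius maps are studied in \cite{AV,DLF}. We will prove the properties we need, including stability under $\Delta$, in Section \ref{S:proj}.

\begin{remark}\label{R:rankone}
Let $\beta$ be non-isotropic and $v^{2}=q_{\beta}$. On weight $\lambda\in\Lambda$ we have $K_{\beta}=\pm v^{\langle\lambda,\beta^{\vee}\rangle}$. After multiplication by units depending on the weight, $E_{\beta}$ and $F_{\beta}$ become the usual generators of $U_{v}(\mathfrak{sl}(2))$. (For odd $\beta$ the sign $(-1)^{\langle\lambda,\beta^{\vee}\rangle/2}$ turns the anticommutator into a commutator.) So the rank one formulas of \cite{Lu} apply. In particular, the characters of the even and odd parts of an object of $\Rep U_{\zeta}$ are invariant under the Weyl group of $\gev$.
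\end{remark}

\begin{remark}\label{R:weight}
For each $i$, some object of $\Rep\g$ has a greatest weight $\lambda$ with $\zeta^{2(\lambda,\alpha_{i})}\neq1$. By \S\ref{SS:g} it is enough to find such a $\lambda$ in $\Lambda$. Take an element of $\Phi$ not orthogonal to $\alpha_{i}$, or a generic weight if $\g=\mathfrak{gl}(1|1)$.
\end{remark}

\section{Whittaker coinvariants}\label{S:Wh}

In this section we prove the first part of Theorem \ref{T:fiber}, in a form that also covers the deformed level.

\begin{theorem}\label{T:exact}
The functor $\Wh$ is exact on $\mathcal{K}_{\Bbbk}$ for $\Bbbk=\C$, $\KK$ and $\OO$. If $\Bbbk$ is a field and $M$ is a subquotient of some $\Ind N$, then $\dim\Wh(M)=\rk M$.
\end{theorem}

The theorem rests on the following lemma.

\begin{lemma}\label{L:free}
Let $\Bbbk$ be a field and $M\in\mathcal{K}_{\Bbbk}$. Weight vectors $m_{1},\dots,m_{r}$ that are linearly independent in $\Wh(M)$ are linearly independent over $U(\gm)$.
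\end{lemma}
\begin{proof}
Choose root vectors $x_{\alpha}$ with $(x_{\alpha},x_{-\alpha})=1$ for $\alpha>0$. For $h\in\h$ put $\bar h_{n}=h_{n}-\delta_{n,-1}\hbar^{-1}(p,h)$. Give $x_{\alpha,n}$ degree $n+\frac12$, give $\bar h_{n}$ degree $n$, and give scalars degree $0$. The degree of a bracket is at most the sum of the degrees. Modulo terms of lower degree, the non-zero brackets are
\begin{gather*}
[x_{\alpha,m},x_{-\alpha,n}]=\delta_{m+n,-1}\hbar^{-1}\alpha(p)\quad(\alpha>0),\qquad [\bar h_{m},x_{\alpha,n}]=\alpha(h)x_{\alpha,m+n},\\
[\bar h_{m},\bar h'_{n}]=m\delta_{m+n,0}\bigl(\hbar^{-1}(h,h')-\tfrac12\mathrm{Kil}(h,h')\bigr).
\end{gather*}

Let $I$ be the right $\ghat$-module induced from a vector $w$ on which $\gm$ acts by $\chi$ and $\h$ acts by a weight $\nu$. Then $w$ is killed by the generators of negative degree. The vectors $wb$, with $b$ an ordered monomial in generators of positive degree, form a basis of $I$. Filter $I$ by the degree of $b$. The displayed relations hold on $\operatorname{gr}I$.

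Since $\alpha(p)\neq0$, the $x_{\alpha,n}$ act on $\operatorname{gr}I$ as free bosons and fermions. Let $j_{n}(h)$ be the normally ordered quadratic expression in them with $[j_{m}(h),x_{\alpha,n}]=\alpha(h)x_{\alpha,m+n}$. By Wick's formula,
$$[j_{m}(h),j_{n}(h')]=-m\delta_{m+n,0}\sum_{\alpha>0}(-1)^{|\alpha|}\alpha(h)\alpha(h')=-\tfrac12m\delta_{m+n,0}\mathrm{Kil}(h,h'),$$
where the sum is over all positive roots. So the operators $\bar h_{n}-j_{n}(h)$ commute with the $x_{\alpha,n}$ and form a Heisenberg algebra with the non-degenerate form $\hbar^{-1}(\,,)$. Therefore $\operatorname{gr}I$ is a Fock module, and only multiples of $w$ are killed by all generators of negative degree.

Let $b$ be a monomial as above of degree $d$. Let $y$ be an ordered monomial in generators of negative degree; such monomials form a basis of $U(\gm)$. Then $wby=0$ if $\deg y<-d$, and $wby=\langle b,y\rangle w$ for a scalar $\langle b,y\rangle$ if $\deg y=-d$. The matrix $\langle b,y\rangle$ is square, and by the last paragraph it is invertible.

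Suppose that $\sum y_{i}m_{i}=0$ with $y_{i}\in U(\gm)$ not all zero. Let $-d$ be the largest degree of a monomial occurring in the $y_{i}$, and say it occurs in $y_{j}$. Let $\nu$ be the weight of $m_{j}$. Choose a functional $w_{j}$ on $\Wh(M)$, supported in weight $\nu$, with $w_{j}(m_{i})=\delta_{ij}$. Then $w\mapsto w_{j}$ extends to a map of right modules $I\to M^{*}$. So $0=w_{j}(b\sum y_{i}m_{i})=\langle b,y_{j}\rangle$ for all $b$ of degree $d$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:exact}]
First let $\Bbbk$ be a field. The algebra $U(\gm)$, graded by the degree in $t^{-1}$, has subexponential growth. So a free module does not embed in a free module of smaller rank, and $\rk\Ind N=\dim N$. Also $\rk M'+\rk(M/M')\leq\rk M$ for any $M'\subset M$. For $M'\subset\Ind N$ with quotient $M''$, right exactness and Lemma \ref{L:free} give
$$\dim N\leq\dim\Wh(M')+\dim\Wh(M'')\leq\rk M'+\rk M''\leq\dim N .$$
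So equality holds throughout, and $\Wh(M')\to\Wh(\Ind N)$ is injective.

Let $H_{i}(M)$ be the homology of $\gm$ with coefficients in $M$ twisted by $-\chi$, so that $H_{0}=\Wh$. Since $\Ind N$ is free, we have shown that $H_{1}(M'')=0$. Passing to direct limits and shifting dimensions, we get $H_{i}=0$ on $\mathcal{K}_{\Bbbk}$ for all $i>0$. This proves exactness. We have seen that $\dim\Wh=\rk$ on submodules of $\Ind N$. For a subquotient $M_{1}/M_{2}$ we get $\rk(M_{1}/M_{2})\leq\rk M_{1}-\rk M_{2}=\dim\Wh(M_{1}/M_{2})$, and Lemma \ref{L:free} gives the reverse inequality.

Now let $\Bbbk=\OO$. By the case of $\C$, the $H_{i}$ with $i>0$ vanish on modules killed by $\ep$, hence on all $\OO$-torsion modules. A torsion free module $M$ embeds in $M\otimes\KK$ with torsion quotient. So by the case of $\KK$ they vanish on torsion free modules, and therefore on all of $\mathcal{K}_{\OO}$.
\end{proof}

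\begin{remark}\label{R:variety}
For $M\in\KL_{\kappa}$ the space $M/t^{-2}\g[t^{-1}]M$ is a finitely generated module over the symmetric algebra of $\g$. Its support in $\gev^{*}$ is the associated variety of $M$, and its fiber at $\kappa p$ is $\Wh(M)$. The proof above works for every $p\in\h$ on which no root vanishes, and the conjugates of such elements are dense in $\gev$. So $M$ is small if and only if its associated variety is not $\gev^{*}$.
\end{remark}

\section{The dynamical KZ equations}\label{S:KZ}

In this section $\hbar$ is a complex number. We construct the tensor structure on $\Wh$ and compute the image of the braiding.

\subsection{Blocks and Stokes matrices}\label{SS:blocks}
Let $\mathfrak{a}$ be spanned by the elements $xf$ of \S\ref{SS:HLZ} with $f(\infty)=0$. Expansion at $\infty$ makes $\chi$ a character of $\mathfrak{a}$. A \emph{block} is a holomorphic family $y(z_{1},\dots,z_{n})$ of functionals on $M_{1}\otimes\dots\otimes M_{n}$ such that
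$$y\circ u=\chi(u)y\quad(u\in\mathfrak{a}),\qquad \partial_{j}y=y\circ L_{-1}^{(j)}.$$
These conditions are compatible, because $[\partial_{j}+L_{-1}^{(j)},xf]=x\,\partial_{j}f$.

Let $M_{j}=\Ind N_{j}$. By partial fractions, $\bigotimes M_{j}$ is freely generated over $U(\mathfrak{a})$ by $N=\bigotimes N_{j}$. Apply the first condition to the functions $(t-z_{j})^{-1-m}$ and use \eqref{E:Sug}. We find that restriction to $N$ identifies blocks with solutions of
\begin{equation}\label{E:KZ}
\partial_{j}y=y\Bigl(p^{(j)}+\hbar\sum_{k\neq j}\frac{\Omega^{jk}}{z_{jk}+t_{j}-t_{k}}\Bigr).
\end{equation}
Here the fraction is expanded in $t_{j},t_{k}$, so it equals $\Omega^{jk}/z_{jk}+O(z_{jk}^{-2})$. The same reduction expresses $y(m_{1}\otimes\dots\otimes m_{n})$ as the value of $y$ on an element of $N$ which is polynomial in the $z_{jk}^{-1}$. If one point $z_{j}$ tends to $\infty$, this element tends to the tensor product of $[m_{j}]$ with the corresponding element for the other factors.

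We may assume that the weights of each $N_{j}$ lie in one coset of $Q$, and we work in one total weight $\nu$ at a time. Then $p^{(j)}$ separates the weights of $N_{j}$, and its eigenvalues differ by imaginary numbers. For $n=2$ we also allow one $N_{j}$ to be any weight $\g$-module with finite dimensional weight spaces.

We need two classical facts. Let $D$ be a diagonalizable matrix whose eigenvalues differ by imaginary numbers. Let $\gamma>0$ be at most half of the distance between any two of them. A function $y(z)$ on a vertical line has \emph{type} $a$ if $e^{-az}y(z)=O(e^{\gamma|\Im z|})$.

\begin{lemma}\label{L:ODE}
Consider the equation $y'=y(D+A(z))$.
\begin{enumerate}
\item[(a)] Let $A=B/z+O(z^{-2})$ be holomorphic at $\infty$. Suppose that the block diagonal part $B_{0}$ of $B$ is scalar on each eigenspace of $D$. Then there is a unique fundamental solution $\Psi=e^{zD}z^{B_{0}}H(z)$ with $H=1+O(1/z)$ as $z\to\infty$ in $\Re z\geq0$. If $A$ depends holomorphically on parameters then so does $H$, and the estimate is locally uniform.
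\item[(b)] Suppose that $\|A\|\leq\delta$ on a vertical line, with $\delta$ small in terms of $D$. Then the space of solutions is the direct sum, over the eigenvalues $a$ of $D$, of the subspaces of type $a$. At each point of the line the corresponding projections differ from the eigenprojections of $D$ by $O(\delta)$, with a constant depending only on $D$. They depend continuously on $A$ in the supremum norm.
\end{enumerate}
\end{lemma}

For (a) see \cite{W}. One finds $H$ by successive approximation, integrating off-diagonal blocks along vertical rays and diagonal blocks along horizontal rays. Part (b) is the roughness of exponential dichotomies \cite{Cop}. One prescribes the $a$-component at a point, integrates each other component from the end of the line at which it grows relative to $e^{az}$, and applies the contraction principle. In (a), the solutions of type $a$ are the $\lambda\Psi$ with $\lambda D=a\lambda$.

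For \eqref{E:KZ} we say type $\mu$ instead of type $\mu(p)$. The type in $z_{j}$ does not depend on the line or on the other variables, since the transport from one line to another is bounded for large $|\Im z_{j}|$.

For two points $(z,0)$, Lemma \ref{L:ODE} gives the solution
$$\Psi(z)=e^{zp^{(1)}}z^{\hbar\Omega_{0}}H(z).$$
Exchanging the two factors gives another solution $\Psi_{-}(z)=e^{z\nu(p)}\Psi^{21}(e^{\pi i}z)$. Define the constant matrix $R=\Psi_{-}\Psi^{-1}$, and write $R=q^{\Omega_{0}}S$. Both asymptotic formulas hold on the ray $\arg z=-\pi/2$. So $z^{-\hbar\Omega_{0}}e^{-zp^{(1)}}Se^{zp^{(1)}}z^{\hbar\Omega_{0}}\to1$ on this ray. This means that
\begin{equation}\label{E:S}
S=1+\sum_{\mu\in Q,\ \Im\mu(p)>0}S_{\mu},
\end{equation}
where $S_{\mu}$ raises the weight of the first factor by $\mu$. The \emph{Stokes matrix} $S$ is an entire function of $\hbar$.

Let $f_{j}:\Ind N_{j}\to\Ind N'_{j}$ be morphisms. They pull blocks back to blocks and preserve types. Comparing leading terms shows that $\lambda\Psi$ pulls back to $\lambda(\Wh f_{1}\otimes\Wh f_{2})\Psi$, and the same holds for $\Psi_{-}$. Thus $\Psi$, $R$ and $S$ are natural with respect to all morphisms of induced modules.

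\subsection{Fusion of induced modules}

\begin{lemma}\label{L:sum}
Let $M\in\KL_{\kappa}$, let $N$ be any finite dimensional $\g[t]$-module, and let $I:N\to\overline{M}$ be a $\g[t]$-map. Then $\psi=\sum_{r}[\pr_{r}I]$ converges absolutely in $\Hom(N,\Wh M)$, locally uniformly in holomorphic parameters. If the spaces $\pr_{r}I(N)$ generate $M$ over $U(\gm)$, then $\psi$ is surjective.
\end{lemma}
\begin{proof}
Put $T_{r}=[\pr_{r}I]$. The operator $\mathcal{N}$ equal to $L_{0}-r$ on $M_{r}$ is an endomorphism of $M$, so it acts on $\Wh(M)$. Formula \eqref{E:Sug} gives
$$(r+\mathcal{N})T_{r}-\tfrac{\hbar}{2}T_{r}C=T_{r-1}\circ(pt).$$
The numbers $r$ lie in finitely many sets $r_{0}+\Z_{\geq0}$, and we get $\|T_{r}\|=O(\|T_{r-1}\|/|r|)$. This proves convergence. The function $f(s)=\sum s^{r+\mathcal{N}}T_{r}$ satisfies $sf'=f(\hbar C/2+s\,pt)$ and $f(1)=\psi$. If a functional $w$ on $\Wh(M)$ has $w\psi=0$, then $wf=0$ identically, and so $wT_{r}=0$ for all $r$. Under the last hypothesis this forces $w=0$.
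\end{proof}

The construction in the next proof is that of Kazhdan and Lusztig \cite{KL}.

\begin{lemma}\label{L:fusion}
The module $\Ind N_{1}\boxtimes\Ind N_{2}$ is free over $U(\gm)$ of rank $\dim(N_{1}\otimes N_{2})$. Near any non-zero value of $\hbar$ these modules and their intertwining operators form a holomorphic family.
\end{lemma}
\begin{proof}
Let $N=N_{1}\otimes N_{2}$, with $\g[t]$ acting through expansions at $1$ and $0$. Intertwining maps from $\Ind N_{1}\otimes\Ind N_{2}$ to $\overline{M}_{3}$ are the same as $\g[t]$-maps $N\to\overline{M}_{3}$. These are the same as continuous $\ghat$-maps $\widehat{M}\to\overline{M}_{3}$, where
$$\widehat{M}=\prod_{d\geq0}U(\gm)_{-d}\otimes N$$
is the module induced from $N$, completed with respect to the degree in $t$.

Let $\widehat{M}^{d}$ be the product of the factors of index at least $d$. Then $x_{n}\widehat{M}^{d}\subset\widehat{M}^{d-n}$. So the series for $L_{0}$ converges and preserves this filtration. It acts on $\widehat{M}^{d}/\widehat{M}^{d+1}$ as $d+\hbar C|_{N}/2$. Each eigenvalue occurs for finitely many $d$. Hence $\widehat{M}$ is the product of the generalized eigenspaces $M_{r}$ of $L_{0}$, which are finite dimensional.

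Put $M=\bigoplus M_{r}$. Lift a basis of $\widehat{M}/\widehat{M}^{1}=N$ to generalized eigenvectors. These freely generate a dense $U(\gm)$-submodule which is graded by $r$, so they freely generate $M$. Continuous $\ghat$-maps commute with $L_{0}$, so they correspond to morphisms $M\to M_{3}$. Thus $M=\Ind N_{1}\boxtimes\Ind N_{2}$.

The same construction works over the ring of holomorphic functions on a small disc. One groups together the eigenvalues $d+\hbar c/2$ that agree at the center, and lets $r$ be their value there. With this meaning of $r$, the proof of Lemma \ref{L:sum} applies to the family.
\end{proof}

\subsection{The tensor structure}\label{SS:tensor}
For a functional $w$ on $\Wh(M_{1}\boxtimes M_{2})$ we write $w(\Y(m_{1},z)m_{2})$ for the sum given by Lemma \ref{L:sum}. We use the same notation for products of intertwining operators. By termwise computation these sums are blocks, restricted to $z_{n}=0$. They extend to all $z_{n}$ by the rule that translating every point by $c$ multiplies a block by $e^{c\nu(p)}$.

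Let $M_{j}=\Ind N_{j}$. By Lemmas \ref{L:sum} and \ref{L:fusion}, the sum $\psi(z):N_{1}\otimes N_{2}\to\Wh(M_{1}\boxtimes M_{2})$ is an invertible solution of \eqref{E:KZ}. So $\psi(z)=J\Psi(z)$ for an isomorphism
$$J:\Wh(M_{1})\otimes\Wh(M_{2})\to\Wh(M_{1}\boxtimes M_{2}),$$
which is natural by \S\ref{SS:blocks}.

Now let $M_{j}$ be a quotient of $\Ind N_{j}$. By the universal property, $M_{1}\boxtimes M_{2}$ is the quotient of $\Ind N_{1}\boxtimes\Ind N_{2}$ by the images of all $f\boxtimes1$ and $1\boxtimes f$, where $f$ maps an induced module into one of the two kernels. So $J$ descends to a natural isomorphism on all of $\KL_{\kappa}$. Suppose that the block of $w$ has total weight $\mu_{1}+\mu_{2}$ and that all its values have type $\mu_{1}$. Then by construction
\begin{equation}\label{E:Jlim}
wJ([m_{1}]\otimes[m_{2}])=\lim_{z\to+\infty}e^{-z\mu_{1}(p)}z^{-\hbar(\mu_{1},\mu_{2})}\,w(\Y(m_{1},z)m_{2}).
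\end{equation}

\begin{lemma}\label{L:three}
For $n=3$, the solutions of \eqref{E:KZ} on $\Re z_{1}>\Re z_{2}>\Re z_{3}$ are spanned by solutions $y$ which have a total weight $\mu_{1}+\mu_{2}+\mu_{3}$, type $\mu_{1}$ in $z_{1}$ and type $\mu_{3}$ in $z_{3}$. For such $y$ and positive $z_{12},z_{23}$ put
$$\tilde y(z_{12},z_{23})=e^{-\sum z_{j}\mu_{j}(p)}\prod_{j<k}z_{jk}^{-\hbar(\mu_{j},\mu_{k})}\,y.$$
Then the two iterated limits of $\tilde y$ as $z_{12},z_{23}\to+\infty$ are equal. Moreover, the leading coefficient of $y$ as $z_{1}\to+\infty$ has type $\mu_{3}$ in $z_{3}$, and symmetrically.
\end{lemma}
\begin{proof}
Where $\Re z_{12}$ and $\Re z_{23}$ are large, apply Lemma \ref{L:ODE}(b) in $z_{1}$ and in $z_{3}$. We get two families of projections of the space of solutions. At each point they differ from the eigenprojections of $p^{(1)}$ and $p^{(3)}$ by $O(1/\Re z_{12})$ and $O(1/\Re z_{23})$. Being uniformly bounded, each family preserves the types defining the other. So the families commute, which proves the first claim. The last claim follows from the continuity in Lemma \ref{L:ODE}(b).

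Let $\phi$ be the component of $\tilde y$ of weight $(\mu_{1},\mu_{2},\mu_{3})$, and let $m=\min(z_{12},z_{23})$. Then $\tilde y=\phi+O(\|\phi\|/m)$. The diagonal block of $\Omega^{jk}$ in this weight is the scalar $(\mu_{j},\mu_{k})$. So \eqref{E:KZ} gives
$$\|d\phi\|=O\Bigl(m^{-1}\|\phi\|\sum_{j<k}|d\log z_{jk}|\Bigr).$$
Hence $\phi(s,s)$ has a limit $\lambda$ as $s\to\infty$, and $\phi(s^{2},s)-\phi(s,s)=O(s^{-1}\log s)$. Thus $\tilde y(s^{2},s)\to\lambda$.

Next let $\phi_{1}$ be the component of $\tilde y$ whose first weight is $\mu_{1}$. For $z_{23}=s$ and $z_{12}\geq s^{2}$ we have $\tilde y=\phi_{1}+O(\|\phi_{1}\|/z_{12})$ and $z_{13}^{-1}=z_{12}^{-1}+O(sz_{12}^{-2})$. The diagonal block of $\Omega^{12}+\Omega^{13}$ is the scalar $(\mu_{1},\mu_{2}+\mu_{3})$. So $\|\partial_{1}\phi_{1}\|=O(sz_{12}^{-2}\|\phi_{1}\|)$, and $\tilde y(\infty,s)-\tilde y(s^{2},s)=O(1/s)$. Therefore one iterated limit is $\lambda$. By symmetry so is the other.
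\end{proof}

The next proposition completes the proof of Theorem \ref{T:fiber}.

\begin{prop}\label{P:tensor}
The pair $(\Wh,J)$ is a tensor functor. It takes the braiding to $\tau R$.
\end{prop}
\begin{proof}
By naturality we may assume $M_{j}=\Ind N_{j}$. Identify the two triple products with one module $M$ as in Theorem \ref{T:HLZ}. The components of $\Y(m_{1},z_{1})\Y(m_{2},z_{2})m_{3}$ span $M$. So Lemma \ref{L:sum} gives a surjection $N_{1}\otimes N_{2}\otimes N_{3}\to\Wh(M)$, which is bijective because $J$ is. Thus functionals $w$ on $\Wh(M)$ correspond bijectively to solutions of \eqref{E:KZ}. Take $w$ corresponding to a solution $y$ as in Lemma \ref{L:three}.

By Lemma \ref{L:ODE}(a), for all $m_{j}\in M_{j}$ the function
$$e^{-z_{1}\mu_{1}(p)}z_{1}^{-\hbar(\mu_{1},\mu_{2}+\mu_{3})}\,w(\Y(m_{1},z_{1})\Y(m_{2},z_{2})m_{3})$$
has a limit $y^{\sharp}(z_{2})$ as $z_{1}\to\infty$ in $\Re z_{1}\geq0$. The convergence is locally uniform for $z_{2}$ in the universal cover of $\C^{\times}$.

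Expand in the functions $z_{2}^{a}\log^{l}z_{2}$. The exponents $a$ lie in finitely many cosets of $\Z$, and $l$ is bounded. So each coefficient is obtained by applying a polynomial in the monodromy and then Cauchy's formula. Taking coefficients therefore commutes with locally uniform limits, including the sum in Lemma \ref{L:sum}. The coefficients $m'$ of the series $\Y(m_{2},z_{2})m_{3}$ span $M_{2}\boxtimes M_{3}$. It follows that all values $w(\Y(m_{1},z_{1})m')$ have type $\mu_{1}$. Now \eqref{E:Jlim} gives
$$y^{\sharp}(z_{2})=w'(\Y(m_{2},z_{2})m_{3}),\qquad w'=wJ([m_{1}]\otimes\,\cdot\,).$$
By Lemma \ref{L:three} this block has type $\mu_{2}$ in $z_{2}$. Using \eqref{E:Jlim} again, we see that one iterated limit of $\tilde y$ is $wJ(1\otimes J)$. The same argument for $\Y(\Y(m_{1},z_{12})m_{2},z_{23})m_{3}$ shows that the other is $wJ(J\otimes1)$. These limits are equal, which proves associativity.

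Since $\Wh(\Vac)=\C$, compatibility with the unit is automatic \cite[\S2.4]{EGNO}. Finally, $[L_{-1}m]=[pm]$ by \eqref{E:Sug}. So the braiding takes $J\Psi(z)$ to $J\tau\Psi_{-}(z)$, as claimed.
\end{proof}

Let $V_{1},V_{2}\in\Rep\g$, and let $\hbar\neq0$ lie outside a suitable closed discrete subset of $\C$. In the proof of Lemma \ref{L:fusion} the eigenvalues with different $d$ are then distinct. As in Lemma \ref{L:generic} we get $\Ind V_{1}\boxtimes\Ind V_{2}=\Ind(V_{1}\otimes V_{2})$, and $\Y(v_{1},z)v_{2}$ has leading term $z^{\hbar\Omega}(v_{1}\otimes v_{2})$. Hence on $V_{1}\otimes V_{2}$
\begin{equation}\label{E:JR}
J=\Psi_{0}\Psi^{-1},\qquad R=(J^{21})^{-1}e^{\pi i\hbar\Omega}J.
\end{equation}
Here $\Psi_{0}=z^{\hbar\Omega}G(z)e^{zp^{(1)}}$ is the solution with $G$ entire and $G(0)=1$. This $J$ is meromorphic in $\hbar\in\C$ and regular at $0$.

\section{Quantization by Stokes matrices}\label{S:Stokes}

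In this section we make $\Wh(M)$ a $U_{\zeta}$-module. We first identify $S$ with $\Theta$ near $\hbar=0$, and then continue analytically to $\hbar=\kappa^{-1}$.

\subsection{The formal Stokes matrix}
Below, $X$ denotes a weight $\g$-module with finite dimensional weight spaces, and $V,V_{j}$ denote objects of $\Rep\g$.

\begin{lemma}\label{L:formal}
The Taylor series at $\hbar=0$ of $J$ on $V_{1}\otimes V_{2}$, and of $S$ on $X\otimes V$ and $V\otimes X$, are given by elements $J,S\in1+\hbar U(\g)^{\otimes2}[[\hbar]]$ of weight zero.
\end{lemma}
\begin{proof}
The Taylor coefficients of $H$ and $G$ satisfy $H_{0}=G_{0}=1$ and
$$H_{n}'+[p^{(1)},H_{n}]=\frac{H_{n-1}\Omega-\Omega_{0}H_{n-1}}{z},\qquad
G_{n}'=\frac{G_{n-1}e^{z\ad p^{(1)}}(\Omega)-\Omega G_{n-1}}{z}.$$
They are determined by the conditions $H_{n}=O(1/z)$ and $G_{n}(0)=0$ for $n>0$. These equations can be solved inductively in finite dimensional subspaces of $U(\g)^{\otimes2}$. Indeed, the right side of the second is entire. The right side of the first is $O(1/z)$, and its component in the kernel of $\ad p^{(1)}$ is $O(z^{-2})$, so the integrals described after Lemma \ref{L:ODE} converge. Finally, $e^{zp^{(1)}}$ enters the formulas for $J$ and $S$ only through conjugation.
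\end{proof}

Let $\Delta_{0}$ be the usual coproduct of $U(\g)$, and put $\Delta_{J}=J^{-1}\Delta_{0}J$. The next proposition is the counterpart for $J$ of Theorem 1.1 of \cite{G}. As there and in \cite{EK}, we find skew-primitive generators and show that the radical of the pairing vanishes. For semisimple Lie algebras see \cite{TL,TLX}.

\begin{prop}\label{P:formal}
There is a weight preserving homomorphism $U\to U(\g)[[\hbar]][\hbar^{-1}]$ taking $K_{\mu}$ to $q^{(\mu,\cdot)}$, $\Delta$ to $\Delta_{J}$ and $\Theta$ to $S$. The leading coefficients of the images of $E_{i},F_{i}$ are non-zero multiples of $e_{i},f_{i}$.
\end{prop}
\begin{proof}
By Proposition \ref{P:tensor} and \eqref{E:JR}, we have
$$(\Delta_{J}\otimes1)R=R^{13}R^{23},\qquad(1\otimes\Delta_{J})R=R^{13}R^{12},\qquad R\Delta_{J}=\Delta_{J}^{op}R$$
on all objects of $\Rep\g$ for small $\hbar$. So these identities hold formally, and the $S_{\mu}$ satisfy \eqref{E:hex}.

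Suppose that $S_{\mu}\neq0$ for some $\mu\notin Q_{+}$, and choose such a $\mu$ with $S_{\mu}$ of least order in $\hbar$. In \eqref{E:hex} the terms with $\nu\neq0,\mu$ have higher order. So the leading coefficient of $S_{\mu}$ is primitive in its first factor, and $\mu$ is a root. By \eqref{E:S} it is positive, which is a contradiction. Thus $S$ is supported on $Q_{+}$.

Now \eqref{E:hex} says that both factors of $S_{\alpha_{i}}$ are skew-primitive. The elements $E\in U(\g)[[\hbar]]$ of weight $\alpha_{i}$ with $\Delta_{J}E=E\otimes K_{i}+1\otimes E$ have leading coefficients in $\C e_{i}$, so they form a module of rank at most one. The same is true for the second factor. The term of first order in $R^{21}R=J^{-1}e^{2\pi i\hbar\Omega}J$ shows that $S_{\alpha_{i}}\neq0$. Hence $S_{\alpha_{i}}=(-1)^{|\alpha_{i}|}E_{i}\otimes F_{i}$ for elements with the required coproducts and leading coefficients. It follows that $S$ satisfies \eqref{E:int}. For $\mu=\alpha_{i}$ this is the relation $[E_{j},F_{i}]=\delta_{ij}(K_{i}-K_{i}^{-1})$.

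Suppose that a homogeneous element of the radical of $\eta$ in the free algebra on the $E_{i}$ has non-zero image $x$. Take one of least height. The radical is a coideal and is stable under the skew derivations that compute brackets with the $F_{j}$. So $x$ is skew-primitive and commutes with all $F_{j}$. Its leading coefficient lies in $\nilp_{+}$ and commutes with all $f_{j}$, which is impossible. The same argument applies to the $F_{i}$, so we have a homomorphism.

Finally, take $\mu$ of least height with $S_{\mu}\neq\Theta_{\mu}$. By \eqref{E:hex} and \eqref{E:int}, the second factor of $S_{\mu}-\Theta_{\mu}$ is skew-primitive and commutes with all $E_{j}$. Its leading coefficient gives the same contradiction.
\end{proof}

\subsection{Analytic continuation}\label{SS:cont}
The operator $E_{i}\otimes F_{i}=\pm S_{\alpha_{i}}$ is entire on $X\otimes V$ and $V\otimes X$. Rescale $E_{i}$ and $F_{i}$ by inverse scalars so that one matrix coefficient of $F_{i}$ on some $V$ equals $1$. Then $E_{i}$ is entire on every $X$, and so $F_{i}$ is meromorphic on every $X$. All identities of Proposition \ref{P:formal} now hold as identities of meromorphic functions of $\hbar\in\C$.

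From here on we assume \eqref{E:level}. Expanding at $\hbar=\kappa^{-1}$ gives an action of $U$ on $X\otimes\KK$. The images of $\dot U$ and of $U(\g)\otimes\KK$ in $\End(V\otimes\KK)$ are equal. Indeed, both are spanned by matrices with meromorphic entries, so we may compare them at $\hbar=0$. There the first is contained in the second, and equality holds because $e_{i}$, $f_{i}$ and $\h$ generate $\g$. Together with Lemma \ref{L:generic} this proves the following.

\begin{lemma}\label{L:overK}
On subquotients $M$ of modules $\Ind_{\KK}N$, the functor $\Wh$ lifts to a fully faithful functor to $\dot U$-modules. Every submodule of $\Wh(M)$ comes from a submodule of $M$.
\end{lemma}

The isomorphism $\Ind N\cong\Ind V$ of Lemma \ref{L:generic} is rational in $\hbar$, and $S$ is natural. So $S=\Theta$ on $X\otimes N\otimes\KK$ and on $N\otimes X\otimes\KK$ for every seed $N$. Call an operator \emph{integral} if it has no pole at $\ep=0$. Since $S$ is entire, each $\Theta_{\mu}$ is integral on these spaces.

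We make one more normalization. Since $E_{i}\otimes F_{i}$ is integral, the order of the pole of $E_{i}$ on $V$ is bounded independently of $V$. Rescale $E_{i}$ and $F_{i}$ by inverse powers of $\ep$ so that $E_{i}$ is integral on every $V$ and is non-zero modulo $\ep$ on some $V$. Then $F_{i}$ is integral on every $X$ and every $N$. By Remark \ref{R:weight} and the relation $[E_{i},F_{i}]=K_{i}-K_{i}^{-1}$, the operator $F_{i}$ is non-zero modulo $\ep$ on some $V$. So $E_{i}$ is also integral on every $X$ and every $N$.

\subsection{Divided powers}

\begin{theorem}\label{T:divided}
For every seed $N$, the algebra $\dot U_{\OO}$ preserves $\Wh(\Ind_{\OO}N)=N\otimes\OO$.
\end{theorem}
\begin{proof}
The elements $E_{\beta},F_{\beta}$ lie in $\A^{\pm}$, so they are integral. It remains to treat the divided powers for a non-isotropic root $\beta$. Take $\xi$ as in Proposition \ref{P:root}(b). Then $\Theta=\Theta'\Theta^{\beta}\Theta''$, where $\xi$ has one sign on the non-zero degrees $\mu$ in $\Theta'$ and the other sign on those in $\Theta''$. By induction on the height, each component of the three factors is a polynomial in the $\Theta_{\mu}$ with integer coefficients. So the operator $E_{\beta}^{n}\otimes F_{\beta}^{(n)}=E_{\beta}^{(n)}\otimes F_{\beta}^{n}$ is integral on $X\otimes N$ and on $N\otimes X$. It is therefore enough to find an $X$ on which no power of $E_{\beta}$ or $F_{\beta}$ vanishes modulo $\ep$.

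Let $\mathfrak{l}$ be the sum of $\h$ and the root spaces with $\xi=0$. It is generated by $\h$ and root vectors $x_{\pm\beta}$ with $(x_{\beta},x_{-\beta})=1$. For $a\in\C$ it has a module with basis $v_{j}$, $j\in a+\Z$, where $v_{j}$ has weight $j\beta$ and
$$x_{-\beta}v_{j}=v_{j-1},\qquad x_{\beta}v_{j}=(\beta,\beta)c_{j}v_{j+1}.$$
Here $c_{j}=-j(j+1)/2$ if $\beta$ is even, and $c_{j}=(2j+1)/4$ if $\beta$ is odd. Let the root spaces with $\xi>0$ act by zero, and let $X(a)$ be the induced $\g$-module. Its weight spaces are finite dimensional, and the one of weight $j\beta$ is $\C v_{j}$.

Define $g(a)$ by $F_{\beta}E_{\beta}v_{a}\equiv g(a)v_{a}$ modulo $\ep$. The operators $E_{i}$ and $F_{i}$ on $X(a)$ are matrix coefficients of Stokes matrices, divided by units that do not depend on $a$. So $g$ is an entire function. The relation $[E_{\beta},F_{\beta}]=K_{\beta}-K_{\beta}^{-1}$ gives
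$$g(a-1)-(-1)^{|\beta|}g(a)=\zeta^{a(\beta,\beta)}-\zeta^{-a(\beta,\beta)}.$$
Hence $g$ is not identically zero, and we can choose $a$ so that $g$ has no zero in $a+\Z$. Then $X(a)$ has the required property.
\end{proof}

A submodule $M\subset\Ind_{\OO}N$ is a sum of images of induced modules. So by Theorem \ref{T:exact}, Lemma \ref{L:overK} and Theorem \ref{T:divided}, $\Wh(M)$ is a $\dot U_{\OO}$-submodule of $N\otimes\OO$. Thus $\Wh$ of any subquotient of $\Ind_{\OO}N$ is a $\dot U_{\OO}$-module. Applying this to the graph of a morphism shows that the action is functorial. In particular, we obtain an exact functor
$$\Wh:\KLb_{\kappa}\to\Rep U_{\zeta}.$$

\begin{prop}\label{P:Jlinear}
Let $M$ be the expansion at $\hbar=\kappa^{-1}$ of the family $\Ind N_{1}\boxtimes\Ind N_{2}$. Then $M$ is a torsion free quotient of some $\Ind_{\OO}N$, and
$$J:(N_{1}\otimes\OO)\otimes_{\OO}(N_{2}\otimes\OO)\to\Wh(M)$$
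is an isomorphism of $\dot U_{\OO}$-modules.
\end{prop}
\begin{proof}
By Lemma \ref{L:fusion}, $M$ is free of finite rank over $U(\gm)\otimes\OO$. Each $M_{r}$ embeds in some $\widehat{M}/\widehat{M}^{d}$, which as a $\g$-module is defined over $\C$. So the generators of $M$ lie in a seed. The map $J$ is holomorphic and invertible at $\hbar=\kappa^{-1}$. To check linearity we may invert $\ep$. By Lemma \ref{L:generic} and naturality we may then assume $N_{j}\in\Rep\g$. In that case linearity is the identity $\Delta(x)=J^{-1}\Delta_{0}(x)J$ for $x=E_{i},F_{i}$, continued from $\hbar=0$.
\end{proof}

\section{Lattices and projective modules}\label{S:proj}

In this section we show that the affine side produces all lattices over $\dot U_{\OO}$. An \emph{affine lattice} is a $\dot U_{\OO}$-module isomorphic to $\Wh(M)$, where $M$ is a torsion free quotient of some $\Ind_{\OO}N$. An example is $V\otimes\OO$ for $V\in\Rep\g$. We write $\bar L=L/\ep L$.

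\begin{theorem}\label{T:lattice}
Every object of $\Rep U_{\zeta}$ is a quotient of a projective object $\bar P$, where $P$ is an affine lattice. Every $\dot U_{\OO}$-module that is free of finite rank over $\OO$ is an affine lattice.
\end{theorem}

The proof occupies the rest of the section.

\subsection{Affine lattices}
A torsion free quotient $L$ of an affine lattice $\Wh(M)$ is affine. Indeed, Lemma \ref{L:overK} gives a quotient $M'$ of $M\otimes\KK$ with $\Wh(M')=L\otimes\KK$. By exactness, $\Wh$ takes the image of $M$ in $M'$ to $L$. Together with Proposition \ref{P:Jlinear}, this shows that affine lattices are closed under direct sums, direct summands and tensor products.

\begin{lemma}\label{L:faithful}
For any $\lambda\in\Lambda$ and $n\geq1$ there are an affine lattice $L$ and a vector $x\in L$ of weight $\lambda$ with the following property. The vectors $F^{(a)}E^{(b)}x$, where both monomials have height at most $n$, are linearly independent modulo $\ep$.

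Moreover, the elements $F^{(a)}E^{(b)}1_{\lambda}$ form an $\OO$-basis of $\dot U_{\OO}$, the $E^{a}$ and $F^{a}$ form bases of $\A^{+}$ and $\A^{-}$, and $\dot U_{\OO}$ is stable under the coproduct and the antipode.
\end{lemma}
\begin{proof}
Take the tensor product over $i$ of the lattices attached to the modules of Remark \ref{R:weight}. It has a vector $v$ of greatest weight with $F_{i}v\not\equiv0$ modulo $\ep$ for all $i$. Let $y\in U^{-}$ have height $k\leq n$. Consider the component of $yv^{\otimes n}$ in which the first $k$ weights are lowered by $\alpha_{i_{1}},\dots,\alpha_{i_{k}}$. It is a multiple of $F_{i_{1}}v\otimes\dots\otimes F_{i_{k}}v\otimes v^{\otimes(n-k)}$. Up to a unit, the coefficient is the pairing of $y$ with the corresponding word in the $E_{i}$.

So if $yv^{\otimes n}$ lies in the lattice, then $\eta(\A^{+},y)\subset\OO$. By Proposition \ref{P:root}(a), this implies that $y$ is an $\OO$-combination of the $F^{(a)}$. By Theorem \ref{T:divided}, that in turn implies that $yv^{\otimes n}$ lies in the lattice. Thus the three conditions are equivalent. It follows that the $F^{(a)}v^{\otimes n}$ are independent modulo $\ep$. It also follows that the $F^{(a)}$ span the lattice dual to $\A^{+}$, so the $E^{a}$ span $\A^{+}$. Since $\A^{+}$ is an algebra, $\Delta(F^{(a)})$ has integral coefficients. The same then holds for the antipode, by induction on the height. These arguments apply equally to the $E^{(b)}$ and a vector $v_{-}$ of least weight.

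By \S\ref{SS:g} we can choose vectors $v'$ of greatest weight and $v''$ of least weight in objects of $\Rep\g$ so that
$$x=x_{+}\otimes x_{-},\qquad x_{+}=v^{\otimes n}\otimes v',\qquad x_{-}=v''\otimes v_{-}^{\otimes n},$$
has weight $\lambda$. Now $F^{(a)}E^{(b)}x$ equals $\pm F^{(a)}x_{+}\otimes E^{(b)}x_{-}$ plus terms whose first factor has larger weight. This proves the independence. Finally, an element of $\dot U_{\OO}1_{\lambda}$ takes $x$ into $L$. Choosing $n$ large, we see that its coefficients in the basis $F^{(a)}E^{(b)}1_{\lambda}$ lie in $\OO$.
\end{proof}

By this lemma and Proposition \ref{P:root}(a), $\Rep U_{\zeta}$ is a rigid braided tensor category. Its simple objects are determined by their highest weights and parities. So the characters of the even and odd parts of a module determine its composition factors.

Let $\uu\subset U_{\zeta}$ be generated by the $1_{\lambda}$, $E_{i}1_{\lambda}$ and $F_{i}1_{\lambda}$. Then $\uu1_{\lambda}$ has a basis of monomials $F^{a}E^{b}1_{\lambda}$ with all exponents $a_{\beta},b_{\beta}<\ell_{\beta}$. So it is a finite dimensional projective $\uu$-module. Finite dimensional $\uu$-modules also form a rigid tensor category. In such a category, projective objects are injective and remain projective after tensoring with any object \cite[\S4.2, \S6.1]{EGNO}.

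\subsection{The Frobenius part}
The next two lemmas give the form of Lusztig's quantum Frobenius map that we need. Let $Q^{\flat}\subset Q$ be spanned by the $\ell_{\beta}\beta$ for non-isotropic $\beta\in\Phi$. For positive such $\beta$ put $\mathbf{e}_{\beta}=E_{\beta}^{(\ell_{\beta})}$ and $\mathbf{f}_{\beta}=F_{\beta}^{(\ell_{\beta})}$. In $U_{\zeta}$, the element $E_{\beta}^{(r+s\ell_{\beta})}$ with $0\leq r<\ell_{\beta}$ is a non-zero multiple of $E_{\beta}^{r}\mathbf{e}_{\beta}^{s}$.

We have $\zeta^{2(\mu,\lambda)}=1$ for $\mu\in Q^{\flat}$ and $\lambda\in\Lambda$. So there is a one dimensional $\uu$-module $\C_{\mu}$ of weight $\mu$ and parity $|\mu|$. For $Y\in\Rep U_{\zeta}$ put
$$Y^{\flat}=\bigoplus_{\mu\in Q^{\flat}}\Hom_{\uu}(\C_{\mu},Y)\subset Y.$$

\begin{lemma}\label{L:flat}
The subspace $Y^{\flat}$ is a $U_{\zeta}$-submodule.
\end{lemma}
\begin{proof}
Let $y\in Y^{\flat}$ and $\ell=\ell_{\beta}$. We show that $\mathbf{e}_{\beta}y$ is killed by all $E_{i},F_{i}$; the case of $\mathbf{f}_{\beta}$ is the same. By Proposition \ref{P:root}(c) we may use the generators $E'_{\gamma},F'_{\gamma}$ instead. The element $E_{\beta}$ and the $F'_{\gamma}$ with $\gamma\neq\beta$ commute with $\mathbf{e}_{\beta}$ up to sign. The bracket of $F_{\beta}$ and $\mathbf{e}_{\beta}$ is a multiple of $E_{\beta}^{\ell-1}$, which kills $y$.

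Let $\gamma\neq\beta$. We saw in Section \ref{S:DJ} that $\ell$ exceeds the length $m$ of the $\beta$-string through $\gamma$. So the quantum Serre relation gives $(\ad E_{\beta})^{\ell}E'_{\gamma}=0$. Dividing by $(\ell)_{q_{\beta}}!$ we get
$$\sum_{s=0}^{\ell}u_{s}E_{\beta}^{(\ell-s)}E'_{\gamma}E_{\beta}^{(s)}=0$$
with units $u_{s}$. All terms with $s<\ell$ kill $y$, so $E'_{\gamma}\mathbf{e}_{\beta}y=0$.
\end{proof}

Let $\D$ be the category of modules with $Y=Y^{\flat}$. It is closed under subquotients, duals and tensor products. All $E_{\beta},F_{\beta}$ act on it by zero, so $\Theta$ acts as $1$. The braiding of $\D$ is therefore the ordinary flip multiplied by $b(\mu,\nu)=(-1)^{|\mu||\nu|}\zeta^{(\mu,\nu)}$.

On $Q^{\flat}$ the bicharacter $b$ is symmetric with values $\pm1$, and $b(\ell_{\beta}\beta,\ell_{\beta}\beta)=1$. Hence it is alternating, and $b(\mu,\nu)=c(\mu,\nu)c(\nu,\mu)$ for some bicharacter $c$ with values $\pm1$. Twisting the tensor structure of the forgetful functor by $c$ gives a symmetric fiber functor from $\D$ to vector spaces. By Tannakian duality, the tensor subcategory generated by $Y\in\D$ is the representation category of an algebraic group $\mathbf{G}_{Y}\subset GL(Y)$.

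\begin{lemma}\label{L:reductive}
The group $\mathbf{G}_{Y}$ is connected and reductive. In particular, $\D$ is semisimple.
\end{lemma}
\begin{proof}
Decompose $\Delta(\mathbf{e}_{\beta})$ according to the value of $\xi$ on the first factor. By Proposition \ref{P:root}(b), the non-zero values all have one sign. The braiding of $\D$ commutes with $\Delta(\mathbf{e}_{\beta})$ and reverses this sign. So only the part with $\xi=0$ acts on $\D\otimes\D$. By the $q$-binomial formula it acts as $\mathbf{e}_{\beta}\otimes K_{\gamma}+1\otimes\mathbf{e}_{\beta}$, where $\gamma=\ell_{\beta}\beta$. It follows that the operator $\tilde{\mathbf{e}}_{\beta}$, equal to $c(\gamma,\mu)\zeta^{(\gamma,\mu)}\mathbf{e}_{\beta}$ on weight $\mu$, is a derivation of the fiber functor. Thus $\tilde{\mathbf{e}}_{\beta}\in\operatorname{Lie}\mathbf{G}_{Y}$. In the same way, changing signs in $\mathbf{f}_{\beta}$ gives $\tilde{\mathbf{f}}_{\beta}\in\operatorname{Lie}\mathbf{G}_{Y}$. The weight grading gives a torus $\mathbf{T}\subset\mathbf{G}_{Y}$.

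A regular function on $\mathbf{G}_{Y}$ is a matrix coefficient $g\mapsto\lambda(gy)$ of an object of $\D$. Suppose it vanishes on $\prod\exp(\C\tilde{\mathbf{f}}_{\beta})\prod\exp(\C\tilde{\mathbf{e}}_{\beta})\mathbf{T}$. By the basis in Lemma \ref{L:faithful}, $\lambda$ then vanishes on the submodule generated by $y$, so the function is zero. Hence this product is dense. Therefore $\mathbf{G}_{Y}$ is connected. By counting dimensions, its Lie algebra is the sum of $\operatorname{Lie}\mathbf{T}$ and of the lines spanned by the non-zero $\tilde{\mathbf{e}}_{\beta},\tilde{\mathbf{f}}_{\beta}$, which have distinct non-zero weights.

The Lie algebra of the unipotent radical is stable under $\mathbf{T}$, so it is a sum of some of these lines. Suppose that $\tilde{\mathbf{e}}_{\beta}$ or $\tilde{\mathbf{f}}_{\beta}$ is non-zero on $Y$. By Remark \ref{R:rankone}, the largest value $m$ of $\langle\mu,\beta^{\vee}\rangle$ on the weights of $Y$ is positive. It is divisible by $\ell_{\beta}$. On a vector of such a weight, $[\tilde{\mathbf{e}}_{\beta},\tilde{\mathbf{f}}_{\beta}]$ acts by a non-zero multiple of the Gaussian binomial coefficient $\binom{m}{\ell_{\beta}}_{q_{\beta}}\equiv m/\ell_{\beta}$. So this bracket is not nilpotent, and neither line lies in the unipotent radical.
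\end{proof}

\subsection{A projective lattice}

\begin{lemma}\label{L:proj}
There is a non-zero affine lattice $P_{0}$ such that $\bar P_{0}$ is projective in $\Rep U_{\zeta}$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:faithful}, there is an affine lattice $L$ such that $Y=\bar L$ contains $\uu1_{0}$ up to parity. This $\uu$-module is injective. So as a $\uu$-module $Y=Y'\oplus Y''$, where $Y'\neq0$ is projective and $Y''$ has no projective summand. Let $\varpi$ be the projection onto $Y'$.

Consider the algebra $B=\End_{\C}(Y)^{\flat}$ in $\D$. Its part of weight $\mu$ is $B_{\mu}=\Hom_{\uu}(\C_{\mu}\otimes Y,Y)$. Let $I$ be the ideal generated by $\varpi B(1-\varpi)$ and $(1-\varpi)B\varpi$. The modules $Y'$ and $\C_{\mu}\otimes Y''$ have no common indecomposable summand. So the weight zero part of $I$ lies in the radical of $B_{0}$. Hence every element of $I$ has ordinary trace zero on $Y$, and $I$ is nilpotent. Thus $\varpi$ is central modulo the radical of $B$.

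The group $\mathbf{G}_{B}$ acts by automorphisms of $B$ with its product twisted by $c$. The twist does not change the radical, which is graded, or the multiplication by $\varpi$. Being connected, $\mathbf{G}_{B}$ fixes the central idempotent $\varpi$ of $B/\operatorname{rad}B$. Since $\mathbf{G}_{B}$ is reductive, this idempotent lifts to an invariant element, and so to an idempotent $\varpi'\in\End_{U_{\zeta}}(Y)$. The idempotents $\varpi$ and $\varpi'$ are conjugate in $B_{0}$. So $Y_{1}=\varpi'Y$ is a non-zero $U_{\zeta}$-summand of $Y$ which is projective over $\uu$.

The functor $Z\mapsto(Z\otimes Y_{1}^{*})^{\flat}=\bigoplus_{\mu}\Hom_{\uu}(\C_{\mu}\otimes Y_{1},Z)$ is exact. Composing it with the functor of invariants on the semisimple category $\D$ gives $\Hom_{U_{\zeta}}(Y_{1},Z)$. So $Y_{1}$ is projective, and hence injective, in $\Rep U_{\zeta}$.

It remains to lift $\varpi'$ to $L$. Suppose that a graded $\OO$-linear idempotent lifts $\varpi'$ and commutes with $\dot U_{\OO}$ modulo $\ep^{n}$. The off-diagonal blocks of the action, divided by $\ep^{n}$, give classes in $\Ext^{1}(Y_{1},\ker\varpi')$ and $\Ext^{1}(\ker\varpi',Y_{1})$. Both groups vanish. So after conjugation by an element of $1+\ep^{n}\End_{\OO}(L)$, the idempotent commutes with $\dot U_{\OO}$ modulo $\ep^{n+1}$. In the limit we get a direct summand $P_{0}$ of $L$ with $\bar P_{0}=Y_{1}$.
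\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lattice}]
For $V\in\Rep\g$ write $\bar V$ for the reduction of the affine lattice $V\otimes\OO$. Let $Z=\bar V$ for $V=U(\g)\otimes_{U(\gev)}\C$. Given $Y\in\Rep U_{\zeta}$, put
$$Y'=(\bar P_{0}\otimes Z)^{*}\otimes Z\otimes Y.$$
The braiding and the evaluation map give a surjection $\bar P_{0}\otimes Y'\to Y$.

By Remark \ref{R:rankone}, $\ch Y'$ is $\ch(\wedge\g_{\bar1})$ times a Weyl group invariant, that is, times a virtual character of $\gev$. By \S\ref{SS:g}, $\ch Y'=\ch V_{1}-\ch V_{2}$ with $V_{1},V_{2}\in\Rep\g$, where characters keep track of parity. So $Y'\oplus\bar V_{2}$ and $\bar V_{1}$ have the same composition factors. Tensoring with $\bar P_{0}$ splits every composition series. Hence $\bar P_{0}\otimes Y'$ is a direct summand of $\bar P_{0}\otimes\bar V_{1}$. This proves the first claim, with $P=P_{0}\otimes(V_{1}\otimes\OO)$.

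Now let $L$ be a $\dot U_{\OO}$-module that is free of finite rank, and choose such a surjection $\bar P\to\bar L$. The obstruction to lifting a map $P\to L/\ep^{n}L$ to $L/\ep^{n+1}L$ lies in $\Ext^{1}(\bar P,\bar L)=0$. So we get a map $P\to L$, which is surjective by Nakayama's lemma. Thus $L$ is a torsion free quotient of an affine lattice.
\end{proof}

\section{Proofs}
It remains to prove Theorems \ref{T:main} and \ref{T:equiv}.

\subsection{Proof of Theorem \ref{T:main}}\label{SS:proofmain}
In Section \ref{S:Stokes} we constructed the exact functor $\Wh:\KLb_{\kappa}\to\Rep U_{\zeta}$. It kills exactly the small modules by Theorem \ref{T:exact}, and $\Wh(\Ind V)=V$ as a graded space.

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:Jlinear}, $J$ is $U_{\zeta}$-linear on induced modules. By Proposition \ref{P:tensor} the braiding goes to $\tau q^{\Omega_{0}}S$. On $N_{1}\otimes N_{2}\otimes\KK$ we have $S=\Theta$, by naturality and Lemma \ref{L:generic}, and both sides are integral. Both statements pass to quotients. So $\Wh$ is a braided tensor functor on $\KL_{\kappa}$.

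We claim that for $M\in\KLb_{\kappa}$ every submodule $Y\subset\Wh(M)$ has the form $\Wh(M')$ with $M'\subset M$. By exactness it is enough to treat $M=\Ind N$. Let $L\subset N\otimes\OO$ be the preimage of $Y$. By Theorem \ref{T:lattice} it is an affine lattice. So by Lemma \ref{L:overK} there is an $\OO$-submodule $M''\subset\Ind_{\KK}N$, stable under $\ghat$, with $\Wh(M'')=L$. By exactness $\Wh(M''\cap\Ind_{\OO}N)=L$. The image $M'$ of this intersection in $\Ind N$ satisfies $\Wh(M')=Y$, which proves the claim.

The functor induced on the Serre quotient is exact and kills no non-zero object, so it is faithful. Let $f:\Wh(M_{1})\to\Wh(M_{2})$ be a morphism. By the claim, its graph is $\Wh(\Gamma)$ for some $\Gamma\subset M_{1}\oplus M_{2}$. The projection $\Gamma\to M_{1}$ has small kernel and cokernel, so it is invertible in the quotient. Its inverse followed by $\Gamma\to M_{2}$ maps to $f$. Thus the functor is full.

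Finally, by Theorem \ref{T:lattice} any $Y\in\Rep U_{\zeta}$ is a quotient of $\Wh(M)$ for some $M\in\KL_{\kappa}$. By the claim, $Y\cong\Wh(M/M')$ for a submodule $M'$, and $M/M'\in\KL_{\kappa}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:equiv}}\label{SS:proofequiv}

\begin{proof}[Proof of Theorem \ref{T:equiv}]
Suppose that $\Vac$ is not simple, and let $M$ be a non-zero proper finitely generated submodule. Since $\Wh(\Vac)=\C$, the functor kills $M$ or $\Vac/M$. So it is not an equivalence.

Suppose that $\Vac$ is simple. Then it is isomorphic to its contragredient. Let $M\in\KL_{\kappa}$ be simple. Its contragredient $M'$ is simple, so it also lies in $\KL_{\kappa}$. The action of $\Vac$ on $M$ gives, by skew-symmetry and adjunction \cite{HLZ}, a non-zero morphism $M\boxtimes M'\to(\Vac)'\cong\Vac$. This morphism is surjective. So $\Wh(M)\otimes\Wh(M')$ maps onto $\C$, and $\Wh(M)\neq0$.

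Every non-zero object of $\KLb_{\kappa}$ has a simple subquotient, so there are no non-zero small modules. By Theorem \ref{T:main}, $\Wh$ is an equivalence on $\KLb_{\kappa}$. All objects then have finite length, and so $\KLb_{\kappa}=\KL_{\kappa}$.
\end{proof}

\end{document}
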